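\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\{0,1\}}
\newcommand{\pr}{\mathbf{Pr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\sgn}{\mathrm{sign}}
\newcommand{\bad}{\mathrm{bad}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\cc}[1]{\mathsf{#1}}

\title{Learning Halfspaces is Inherently Sequential,\\ Even for Improper Learners}
\author{Claude}
\date{Autonomous unpublished manuscript}

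\begin{document}
\maketitle

\begin{abstract}
Proper PAC learning of halfspaces is equivalent to linear programming. Diakonikolas, Tzamos and Kane
showed that an \emph{improper} learner can avoid solving linear programs, and used this freedom to
learn halfspaces in strongly polynomial time. We ask whether the same freedom overcomes the other
classical barrier for linear programming, its $\cc{P}$-completeness. We prove that it does not.
Assuming that Learning Parity with Noise is subexponentially hard, we show that any polynomial-size,
polylogarithmic-depth learner for \emph{noiseless} halfspaces with error $0.49$, whatever its
hypotheses look like, can be used to evaluate arbitrary circuits in polylogarithmic depth.
A uniform learner of this kind would imply $\cc{PSPACE}=\cc{EXP}$.

In contrast, we show unconditionally that halfspaces in dimension $d$ can be learned to error
$1/2-\Omega(1/d^2)$ in polynomial size and polylogarithmic depth, under every distribution. The
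algorithm replaces the Forster transform by a single linear dependency. Under the assumptions above,
weak and strong learnability are therefore inequivalent in parallel: accuracy boosting cannot be
parallelized, even by non-black-box methods, and even for halfspaces.
\end{abstract}

\section{Introduction}

\subsection{Halfspaces and the Barriers for Linear Programming}

A \emph{halfspace} is a function of the form $f(x)=\sgn(w\cdot x-\theta)$. In the distribution-free
PAC model~\cite{Val84}, a learner sees independent examples $(x,f(x))$, with $x$ drawn from an
arbitrary unknown distribution, and must predict $f$ on fresh points. The textbook solution finds a
consistent halfspace by linear programming (LP). Conversely, a \emph{proper} learner, which is
required to output a halfspace, can be used to solve linear programs. Proper learning therefore
inherits two classical barriers from LP.

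\paragraph{Strongly Polynomial Time}
The first barrier was Smale's ninth problem, which asks for a strongly polynomial LP algorithm.
Diakonikolas, Tzamos and Kane~\cite{DTK23} went around it. They computed approximate Forster
transforms in strongly polynomial time, and used them to learn halfspaces \emph{improperly}, with
decision lists of halfspaces as hypotheses. High-precision Forster transforms followed~\cite{DR24},
and a strongly polynomial algorithm for LP itself was announced in 2026 by OpenAI
(see~\cite{LTF26} for an account and a faster version).

\paragraph{Parallel Time}
The second barrier is still standing. LP is $\cc{P}$-hard~\cite{DLR79}, so it is not expected to
have an algorithm of polylogarithmic depth. Vitter and Lin~\cite{VL92}, who introduced parallel PAC
learning, deduced that halfspaces are not \emph{properly} learnable in $\cc{NC}$ unless
$\cc{P}\subseteq\cc{RNC}$. Their argument says nothing about other hypotheses (see the discussion
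in~\cite{LS13}), and~\cite{DTK23} shows that this gap should be taken seriously. This leads to the
question studied here:
\begin{center}
\emph{Can an improper learner learn halfspaces in polylogarithmic parallel time?}
\end{center}
Theorem~\ref{thm:main} and Corollary~\ref{cor:space} give a negative answer under standard
assumptions. To our knowledge, this is the first representation-independent hardness result for
learning a single noiseless halfspace that applies to arbitrary parallel algorithms.

\subsection{Weak Learning, Strong Learning, and Parallelism}

To place no restriction on the form of the hypothesis, we work in the prediction
model~\cite{HLW94}, where training and evaluation are merged into one circuit.

\begin{definition}[Predictor]\label{def:pred}
A \emph{predictor} in dimension $d$ is a randomized Boolean circuit $A$ of fan-in two that maps $m$
labeled points and one unlabeled point of $\B^d$ to a label in $\{\pm1\}$. It has \emph{advantage}
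$\gamma$ if, for every halfspace $f$ and every distribution $\mathcal D$ on $\B^d$,
\[
\pr\big[A\big((x_1,f(x_1)),\dots,(x_m,f(x_m)),x\big)=f(x)\big]\ \ge\ 1/2+\gamma ,
\]
where $x_1,\dots,x_m,x$ are independent draws from $\mathcal D$. A family $(A_d)$ is \emph{uniform}
if $A_d$ can be printed using $\polylog(d)$ work space.
\end{definition}

Any PAC learner that runs in randomized $\cc{NC}$, and whose hypotheses can be evaluated in
$\cc{NC}$, gives uniform predictors of polynomial size, polylogarithmic depth and constant advantage.

For sequential algorithms, advantage $1/\poly(d)$ is as good as constant advantage, by
boosting~\cite{Sch90}. Known boosters use many adaptive rounds, and this is unavoidable if they
access the weak learner as an oracle~\cite{LS13,KL24,LWY24,CHL24}. Oracle bounds leave open a
second question:
\begin{center}
\emph{If a natural class is weakly learnable in parallel, must it be strongly learnable in parallel?}
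\end{center}
We show that halfspaces are a counterexample.

\subsection{Our Results}

Our main cryptographic assumption concerns Learning Parity with Noise (LPN) at a constant noise
rate. The fastest known algorithm for this problem takes time $2^{O(n/\log n)}$~\cite{BKW03}, and we
need much less hardness than that. We say that a sequence of random strings is
\emph{$T$-pseudorandom} if no circuit of size $T$ distinguishes any finite initial segment of it from
independent uniform strings with advantage more than $1/T$.

\begin{assumption}[Subexponential LPN]\label{as:lpn}
There are a dyadic rational $\tau\in(0,1/2)$ and a rational $\delta\in(0,1/2)$ with the following
property for all large $n$. Let $s,a_1,a_2,\ldots\in\B^n$ be uniform and let
$e_1,e_2,\ldots$ be Bernoulli$(\tau)$, all independent. Then the sequence
$(a_i,\ a_i\cdot s+e_i \bmod 2)$ is $2^{n^{1/2+\delta}}$-pseudorandom.
\end{assumption}

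We obtain better parameters from a noise-free variant, the weak pseudorandom function proposed by
Boneh, Ishai, Passel\`egue, Sahai and Wu~\cite{BIPSW18}. It has been studied less than LPN. Let
$F_s(a)=1$ if the integer $a\cdot s$ is congruent to $3$, $4$ or $5$ modulo $6$, and let $F_s(a)=0$
otherwise.

\begin{assumption}[Rounding modulo $6$]\label{as:six}
There is an integer $\kappa\ge1$ such that, for all large $n$ and independent uniform
$s,a_1,a_2,\ldots\in\B^n$, the sequence $(a_i,F_s(a_i))$ is $2^{n/(\log n)^{\kappa}}$-pseudorandom.
\end{assumption}

The size of the computations that we can embed in dimension $d$ is $L(d)=2^{\ell(d)}$, where
\begin{equation}\label{eq:ell}
\ell(d)=
\begin{cases}
\big\lfloor(\log d)^{\delta/2}\big\rfloor & \text{under Assumption~\ref{as:lpn}},\\[3pt]
\big\lfloor\log d/(\log\log d)^{\kappa+5}\big\rfloor & \text{under Assumption~\ref{as:six}}.
\end{cases}
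\end{equation}
In both cases $L(d)$ grows faster than every power of $\log d$.

\begin{theorem}[Halfspace Prediction is as Hard as Circuit Evaluation]\label{thm:main}
Suppose that Assumption~\ref{as:lpn} or Assumption~\ref{as:six} holds. Let $(A_d)$ be predictors of
size $\poly(d)$, depth $D(d)$ and advantage at least $1/L(d)$. Then, for all large $d$, the monotone
circuit value problem on $L(d)$ gates is decided with error at most $1/3$ by a randomized circuit of
size $\poly(d)$ and depth $D(d)+\polylog(d)$. If $(A_d)$ is uniform, so are these circuits.
\end{theorem}

Monotone circuit value is $\cc{P}$-complete~\cite{Gol77}. So a learner of polylogarithmic depth would
give randomized circuits of quasi-polynomial size and polylogarithmic depth for every problem in
$\cc{P}$, including LP. For uniform learners, this can be stated in terms of standard classes.

\begin{corollary}\label{cor:space}
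Under either assumption, let $(A_d)$ be uniform predictors of size $\poly(d)$, depth $D(d)$ and
advantage at least $1/L(d)$ (for example, $0.01$).
\begin{enumerate}
\item If $\cc{PSPACE}\ne\cc{EXP}$, then $D(d)$ is not polylogarithmic.
\item If $\cc{P}\not\subseteq\cc{SPACE}(N^{\epsilon})$ for some $\epsilon>0$, where $N$ is the input
length, then there is $c>0$ such that $D(d)\ge L(d)^{c}$ for infinitely many $d$.
\end{enumerate}
\end{corollary}

Our second theorem is unconditional. It makes no margin assumption.

\begin{theorem}[Weak Learning in Polylogarithmic Depth]\label{thm:weak}
There are uniform predictors of size $\poly(d)$ and depth $\polylog(d)$ that use $O(d^3)$ examples
and have advantage $\Omega(1/d^2)$.
\end{theorem}

Thus, under Assumption~\ref{as:lpn} and $\cc{PSPACE}\neq\cc{EXP}$, the equivalence of weak and strong
learning fails in $\cc{NC}$. Under Assumption~\ref{as:six} the transition is located fairly sharply:
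advantage $d^{-O(1)}$ is achievable in parallel, while advantage $d^{-1/(\log\log d)^{O(1)}}$ is not.

\begin{remark}[Scope]
The reduction has quasi-polynomial size, and the depth lower bound is $d^{o(1)}$. The halfspaces that
it constructs have very small margin, so it does not settle the large-margin question studied
in~\cite{LS13}.
\end{remark}

\subsection{Our Techniques}

\paragraph{Encryption with Linear Decryption}
Hardness of improper learning usually comes from an encryption scheme whose decryption function lies
in the concept class. No secure scheme has error-free decryption by a halfspace, because halfspaces
are learnable. However, there are secure schemes in which a linear function of polynomially many
features returns the plaintext \emph{exactly}, except on a rare event. Such schemes underlie hardness
results for \emph{noisy} halfspaces. We use two further properties: the rare event is independent of
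the plaintext, and the sender knows when it occurs.

\paragraph{Passing the Errors Backwards}
To remove the noise, we encrypt the label and let a second ciphertext repair the first. The second
ciphertext normally encrypts $0$. It encrypts the label when the first one is about to fail, and its
decryption receives a much larger weight. A third ciphertext repairs the second in the same way, and
so on. If the last repair is written in the clear, the data are consistent with a halfspace, with no
errors at all. If the last repair is erased, the ciphertexts become pseudorandom one after another,
and the label is hidden.

\paragraph{From Chains to Circuits}
We run these repairs backwards along the wires of a monotone circuit, starting from its output. An OR
gate encrypts its message on both incoming wires. An AND gate encrypts one share of it on each. An
input writes its message in the clear if it is true, and erases it if it is false. Since failures do
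not depend on plaintexts, all gates can be processed simultaneously, with no knowledge of their
values. We prove that the examples are consistent with a halfspace if the circuit outputs $1$, and
that their labels are essentially unpredictable if it outputs $0$.

\paragraph{A Substitute for the Forster Transform}
The property of radial isotropic position that is used in learning is that no linear function is
concentrated on a few of the rescaled points. We obtain this property in one step. We tensor each
point with a column of a fixed incoherent matrix $G$, and take as scaling factors the coefficients of
any linear dependency among the resulting vectors. The values of every linear function on the
rescaled points then form a vector in $\ker G$, and all such vectors are spread out.

\subsection{Related Work}

\paragraph{Limits on Parallel Learning}
The closest earlier result is the hardness of proper learning in~\cite{VL92}. Long and
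Servedio~\cite{LS13} gave a parallel learner whose depth is nearly linear in the inverse margin.
Daniely and Feldman~\cite{DF19} showed that non-adaptive statistical query algorithms cannot learn
halfspaces efficiently. Their bound, like those for boosting, restricts access to the data, whereas
our predictors see the whole sample. Fischlin~\cite{Fis01} used one-way functions to construct
classes that need many rounds of queries.

\paragraph{Sources of the Tools}
Interpolating a parity on the middle layers of the cube was used by Daniely~\cite{Dan16} for the
hardness of agnostic learning, and by Alman and Williams~\cite{AW17} for matrix rigidity. Agnostic
hardness from subexponential LPN appears in~\cite{BBTV25}, and lattice-based results for noisy
halfspaces appear in~\cite{DKMR22,Tie23}. Section~\ref{sec:pads} adapts this known idea. Our handling
of AND and OR gates follows Yao's computational secret sharing (see~\cite{VNSRK03}). Deriving
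average-case sequentiality from a worst-case assumption by garbling is due to Bitansky et
al.~\cite{BGJPVW16}. The new ingredient is to pass decryption failures along the wires in place of
keys, which makes the entire reconstruction procedure a single halfspace. Section~\ref{sec:weak}
combines Forster's spreading argument~\cite{For02} with a tensoring step in the spirit of
Sarkaria~\cite{Sar92} and the incoherent matrices of DeVore~\cite{DeV07}.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:pads} constructs the encryption scheme.
Section~\ref{sec:red} describes and analyzes the reduction, and Section~\ref{sec:full} deduces
Theorem~\ref{thm:main} and Corollary~\ref{cor:space}. Section~\ref{sec:weak}, which can be read
independently, proves Theorem~\ref{thm:weak}. Section~\ref{sec:conc} lists open problems.

\section{Preliminaries}\label{sec:prelim}

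\paragraph{Basic Notation}
Logarithms are to base $2$. Inner products are over $\R$ unless a modulus is stated, and $\oplus$ is
bitwise addition modulo $2$. We use Hoeffding's inequality in the following form: a sum of at most $n$
independent $\B$-valued variables exceeds its mean by $t$ or more with probability at most
$\exp(-2t^2/n)$, and the same holds for deviations below the mean.

\paragraph{Monotone Circuits}
An instance $C$ of \emph{monotone circuit value} has gates $1,\dots,L$, each of type $0$, $1$, AND or
OR. Each AND or OR gate $g$ has two incoming \emph{wires}, $(g,1)$ and $(g,2)$. Each of them
\emph{enters} $g$ and \emph{leaves} some gate $g'<g$. There are at most $2L$ wires. A gate is
\emph{true} or \emph{false} according to its value, and the task is to decide whether gate $L$ is
true. This problem is $\cc{P}$-complete under logspace reductions~\cite{Gol77}. Smaller instances can
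be padded with unused gates.

\paragraph{Standard Facts}
The first two facts are needed only for Corollary~\ref{cor:space}, and the third only for
Theorem~\ref{thm:weak}.

\begin{fact}[\cite{Bor77}]\label{fact:space}
A uniform circuit of size $\poly(d)$ and depth $D\geq 1$ can be evaluated in space $D\cdot\polylog(d)$.
\end{fact}

\begin{fact}[\cite{NW94,BFNW93}; see~\cite{KvM02} for the space-bounded setting]\label{fact:nw}
Let $h_n$ be Boolean functions on $\poly(n)$ bits that are uniformly computable in space $\poly(n)$
and require circuits of size $2^{n^{\Omega(1)}}$ for all large $n$. Then for every $S$ there is a
generator from $\polylog(S)$ bits to $S$ bits that fools all circuits of size $S$ with error $1/10$,
and whose output bits are uniformly computable in space $\polylog(S)$.
\end{fact}

\begin{fact}[\cite{BGH82,Ber84,Mul87}]\label{fact:la}
Bases of the kernel and of the column space of a rational matrix, and the inverse of a nonsingular
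rational matrix, are computable by uniform circuits of polynomial size and polylogarithmic depth.
\end{fact}

\section{Encryption with Linear Decryption}\label{sec:pads}

Our ciphertexts consist of a pseudorandom pad, to which a fixed mask is added when the plaintext
is~$1$.

\begin{definition}[Linear Pad Scheme]\label{def:pad}
A \emph{$(q,\eta,T)$-linear pad scheme} consists of a mask $z\in\B^k$, a feature map
$\phi:\B^k\to\B^q$ whose first coordinate is identically $1$, and, for each key $s\in\B^n$, a vector
$u_s\in\R^q$ and functions $P_s(\rho)\in\B^k$ and $\bad_s(\rho)\in\B$ of a uniform coin string $\rho$.
They must satisfy:
\begin{enumerate}
\item For every $s$, we have $\pr_\rho[\bad_s(\rho)=1]\le\eta$.
\item If $\bad_s(\rho)=0$, then $u_s\cdot\phi\big(P_s(\rho)\oplus bz\big)=b$ for both $b\in\B$.
\item For independent uniform $s,\rho_1,\rho_2,\dots$, the sequence
$P_s(\rho_1),P_s(\rho_2),\dots$ is $T$-pseudorandom.
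\end{enumerate}
\end{definition}

Property 3 is required only against adversaries that do \emph{not} see the bits $\bad_s(\rho_i)$.

\begin{proposition}\label{prop:pads}
Under either assumption, for all large $d$ there is a $(q,\eta,T)$-linear pad scheme with
\[
q=d^{o(1)},\qquad \eta=L(d)^{-3},\qquad T=d^{\omega(1)}.
\]
Keys and coin strings have length $\polylog(d)$. The values $P_s(\rho)$ and $\bad_s(\rho)$, and any
given coordinate of $\phi$, are computable in time $\polylog(d)$.
\end{proposition}

\begin{proof}
Write $\Lambda=\log d$ and $\ell=\ell(d)$. In both cases we will have $\ell\le n$. Let
$\beta=\lceil K\sqrt{n\ell}\,\rceil$ for a large constant $K$. For a key $s$ of Hamming weight $|s|$,
let $J_s$ be the set of integers within distance $\beta$ of $|s|/2$. For uniform $a\in\B^n$,
\begin{equation}\label{eq:window}
\pr[a\cdot s\notin J_s]\le 2\exp(-2K^2\ell).
\end{equation}
Since $|J_s|\le2\beta+1$, every real function on $J_s$ agrees there with a polynomial of degree at
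most $2\beta$.

We will decrypt with a real polynomial of some degree $\Delta$ in the $k$ bits of the ciphertext. We
then let $\phi$ list all products of $\Delta$ factors, each of which is either $1$ or a bit of the
ciphertext, and let $u_s$ be a coefficient vector of the polynomial. Thus $q=(k+1)^\Delta$.

\medskip\noindent\textbf{Under Assumption~\ref{as:lpn}.}
Let $n=\lceil\Lambda^{2-2\delta}\rceil$, and let $r$ be the least odd integer exceeding $K\ell$. The
coins specify independent uniform $a_1,\dots,a_r\in\B^n$ and Bernoulli$(\tau)$ bits $e_1,\dots,e_r$.
Set
\[
P_s(\rho)=\big(a_j,\ a_j\cdot s+e_j\bmod 2\big)_{j\le r},
\]
and let $z$ have a $1$ exactly in the last position of each of these $r$ pairs. Put $\bad_s(\rho)=1$
if $a_j\cdot s\notin J_s$ for some $j$, or if $\sum_je_j>r/2$. This event has probability at most
\[
2r\exp(-2K^2\ell)+\exp\big(-2(1/2-\tau)^2r\big)\le2^{-3\ell},
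\]
when $K$ is large enough in terms of $\tau$. This is Property 1.

Let $Q_s$ have degree at most $2\beta$ and satisfy $Q_s(t)=(-1)^t$ on $J_s$. Let $M$ be the
multilinear polynomial that equals $1$ on points of $\{\pm1\}^r$ with a majority of $-1$'s, and $0$ on
the other points. We decrypt a ciphertext $(a_j,c_j)_{j\le r}$ as
\[
M(v_1,\dots,v_r),\qquad v_j=Q_s(a_j\cdot s)\,(1-2c_j).
\]
If $\bad_s(\rho)=0$ and the plaintext is $b$, then $v_j=(-1)^{e_j+b}$ for all $j$, and most $e_j$ are
$0$. The result is therefore $b$, which is Property 2.

We have $\Delta=r(2\beta+1)$ and $k=r(n+1)$, so
\[
\log q=O\big(\ell^{3/2}\sqrt n\,\log n\big)=O\big(\Lambda^{1-\delta/4}\log\Lambda\big)=o(\Lambda).
\]
Pads are just batches of LPN samples. Hence Property 3 holds with
$\log T=n^{1/2+\delta}\ge\Lambda^{1+\delta-2\delta^2}$, which is $\omega(\Lambda)$ because
$\delta<1/2$.

\medskip\noindent\textbf{Under Assumption~\ref{as:six}.}
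Let $n=\lceil\Lambda(\log\Lambda)^{\kappa+1}\rceil$, let $\rho=a\in\B^n$, and set
$P_s(\rho)=(a,F_s(a))$ and $z=(0,\dots,0,1)$. Put $\bad_s(\rho)=1$ if $a\cdot s\notin J_s$.
Property 1 follows from~\eqref{eq:window}. Let $Q_s$ interpolate on $J_s$ the indicator of the
residues $3,4,5$ modulo $6$. We decrypt $(a,c)$ as $c+Q_s(a\cdot s)-2c\,Q_s(a\cdot s)$. This equals
$c\oplus F_s(a)$ when $\bad_s(\rho)=0$, which gives Property 2. Here
$\Delta=2\beta+1=O(\Lambda/(\log\Lambda)^2)$, so $\log q=O(\Lambda/\log\Lambda)$. Property 3 holds
with $\log T=n/(\log n)^\kappa=\Omega(\Lambda\log\Lambda)$.

In both cases $n$, $k$ and $\Delta$ are $\polylog(d)$, which gives the efficiency claims.
\end{proof}

\section{Embedding a Circuit in a Halfspace}\label{sec:red}

Throughout this section, $d$ is large, $L=L(d)$, and the scheme is the one from
Proposition~\ref{prop:pads}. Fix an instance $C$ with $L$ gates.

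\subsection{Sampler Pseudocode}

Each wire $e$ has its own key $s_e$. The keys are chosen once and are shared by all examples.
Algorithm~\ref{alg:sample} generates a single example. The point $x$ consists of one block of $16q^2$
bits for each gate, followed by zeros. The blocks fit because $16Lq^2=d^{o(1)}$.

\begin{algorithm}[ht]
\caption{Generating one labeled example}\label{alg:sample}
\begin{algorithmic}[1]
\Function{Sample}{circuit $C$, keys $(s_e)$}
\State Draw $y\in\{\pm1\}$ uniformly.
\State For every wire $e$ and every $\sigma\in\{\pm1\}$, draw fresh coins $\rho_e^\sigma$.
\State Call a wire $e$ \emph{flagged} if $\bad_{s_e}(\rho_e^\sigma)=1$ for some $\sigma$.
\State Call a gate $g$ \emph{active} if $g=L$ or some flagged wire leaves $g$.
\State Set the \emph{message} bit $\mu_g^\sigma\gets1$ if $g$ is active and $y=\sigma$, and
$\mu_g^\sigma\gets0$ otherwise.
\For{every gate $g$, in parallel}
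 \If{$g$ has type $0$} let block $g$ be zero.
 \ElsIf{$g$ has type $1$} let block $g$ be $(\mu_g^{+1},\mu_g^{-1},0,\dots,0)$.
 \Else
  \For{$\sigma\in\{\pm1\}$}
   \If{$g$ is an OR gate} set $b^\sigma_{(g,1)}=b^\sigma_{(g,2)}=\mu_g^\sigma$.
   \Else\ draw the bits $b^\sigma_{(g,1)},b^\sigma_{(g,2)}$ uniformly subject to
   $b^\sigma_{(g,1)}\oplus b^\sigma_{(g,2)}=\mu_g^\sigma$.
   \EndIf
   \State For both wires $e$ entering $g$, set
   $c_e^\sigma\gets P_{s_e}(\rho_e^\sigma)\oplus b_e^\sigma z$.
  \EndFor
  \State Let $\psi_g\in\B^{4q}$ be the concatenation of the four vectors $\phi(c_e^\sigma)$.
  \State Let block $g$ be $\psi_g\otimes\psi_g$.
 \EndIf
\EndFor
\State \Return $(x,y)$, where $x\in\B^d$ consists of the blocks followed by zeros.
\EndFunction
\end{algorithmic}
\end{algorithm}

The sampler uses the types of the gates and the wiring, but never the value of an AND or OR gate.

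For a predictor $A$ that uses $m$ examples, consider the following \emph{experiment}. Draw independent
uniform keys, call \textsc{Sample} $m+1$ times with these keys, and ask $A$ for the label of the last
point, given the first $m$ examples. Let $p_A(C)$ be the probability that the answer is correct.

\subsection{Case I: The Output Gate is True}

\begin{proposition}\label{prop:yes}
If gate $L$ is true, then for every choice of keys there is $w\in\R^d$ such that $y\,(w\cdot x)>0$ for
\emph{every} possible output $(x,y)$ of \textup{\textsc{Sample}}. Consequently, if $A$ has advantage
$\gamma$, then $p_A(C)\ge1/2+\gamma$.
\end{proposition}

Fix the keys, and write $\mu_g=\mu_g^{+1}-\mu_g^{-1}$. This equals $y$ if $g$ is active and $0$
otherwise. We first show that the message of a true gate can usually be read by a linear form.

\begin{lemma}\label{lem:read}
For every true gate $g$ there is a linear form $R_g$ on $\R^d$ such that $R_g(x)=\mu_g$ in every run
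of \textup{\textsc{Sample}} in which no flagged wire enters $g$ from a true gate.
\end{lemma}

\begin{proof}
If $g$ has type $1$, take the difference of the first two coordinates of its block. Otherwise, for a
wire $e$ entering $g$, put $r_e^\sigma=u_{s_e}\cdot\phi(c_e^\sigma)$. By Property 2, we have
$r_e^\sigma=b_e^\sigma$ unless $e$ is flagged. Since $\psi_g$ has a constant coordinate, every
polynomial of degree at most two in the four numbers $r_e^\sigma$ is a linear form in
$\psi_g\otimes\psi_g$.

If $g$ is an OR gate, some wire $e$ enters it from a true gate, and we take $R_g=r_e^{+1}-r_e^{-1}$.
If $g$ is an AND gate, both of its wires $e,e'$ come from true gates, and we take
\[
R_g=\sum_{\sigma\in\{\pm1\}}\sigma\,\big(r_e^\sigma+r_{e'}^\sigma-2\,r_e^\sigma r_{e'}^\sigma\big).
\]
When neither wire is flagged, the expression in parentheses is
$b_e^\sigma\oplus b_{e'}^\sigma=\mu_g^\sigma$.
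\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:yes}]
Let $B$ be an upper bound on $|R_g(x)|$ over all true $g$ and all $x\in\B^d$. Let $W=B+2$, and define
$w$ by
\[
w\cdot x=\sum_{g\text{ true}}W^{-g}R_g(x).
\]
Consider any run of \textsc{Sample}. Let $g^*$ be the smallest gate that is both true and active. It
exists because gate $L$ is true and active.

Let $g\le g^*$ be true. If a flagged wire entered $g$ from a true gate $g'$, then $g'<g^*$ would be
true and active, which is impossible. So Lemma~\ref{lem:read} applies to $g$. It gives $R_g(x)=0$ for
all true $g<g^*$, and $R_{g^*}(x)=y$. Therefore
\[
y\,(w\cdot x)\ \ge\ W^{-g^*}-B\sum_{g>g^*}W^{-g}\ \ge\ W^{-g^*}\Big(1-\frac{B}{W-1}\Big)\ >\ 0 .
\]
Conditioned on the keys, the $m+1$ examples are thus independent, identically distributed, and labeled
by the halfspace $\sgn(w\cdot x)$. The bound on $p_A(C)$ follows from Definition~\ref{def:pred}.
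\end{proof}

\subsection{Case II: The Output Gate is False}

\begin{proposition}\label{prop:no}
If gate $L$ is false and $A$ has size $\poly(d)$, then for all large $d$,
\[
p_A(C)\le 1/2+2L\eta+2L/T .
\]
\end{proposition}

We cannot apply pseudorandomness to all wires at once. The flags depend on the keys, and they are
encrypted elsewhere in the example. Indeed, we make no secrecy claim about the wires that leave true
gates. We treat the false gates one at a time, in increasing order.

For $0\le t\le L$, let $H_t$ be the experiment with the following two changes, made in all $m+1$
examples and for every \emph{false} gate $g\le t$:
\begin{itemize}
\item[(a)] the message bits $\mu_g^{+1},\mu_g^{-1}$ are set to $0$;
\item[(b)] on every wire $e$ leaving $g$, the pads $P_{s_e}(\rho_e^\sigma)$ are replaced by
independent uniform strings.
\end{itemize}
Let $p_t$ be the probability that $A$ is correct in $H_t$, so that $p_0=p_A(C)$. Let $\nu_t$ be the
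number of wires leaving gate $t$.

\begin{claim}\label{cl:step}
For $1\le t\le L$, we have $|p_t-p_{t-1}|\le\nu_t/T$.
\end{claim}

\begin{proof}
If gate $t$ is true, the two experiments are the same. Suppose that it is false.

We first show that making change (a) for gate $t$ in $H_{t-1}$ does not alter the joint distribution
of the labeled examples. The message of gate $t$ is used only to form block $t$. In particular, it
affects no flag. There are three cases.
\begin{itemize}
\item If $t$ has type $0$, its block is zero regardless of the message.
\item If $t$ is an OR gate, both of its wires leave false gates smaller than $t$. Their pads are
already uniform and are used nowhere else. So all four ciphertexts are uniform and independent of
everything outside this block, whatever the message is.
\item If $t$ is an AND gate, at least one of its wires, say $e$, leaves a false gate smaller than $t$.
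As before, the ciphertexts on $e$ can be generated as fresh uniform strings, without using the bits
$b_e^\sigma$. What remains are the shares $b_{e'}^\sigma$ on the other wire. Each of them, without its
partner, is a fresh uniform bit, whatever the message is.
\end{itemize}

Now suppose that change (a) has been made. The flags of the wires leaving $t$ were used only to
compute the message of $t$, so they are no longer needed. Hence, for a wire $e$ leaving $t$, the
experiment uses the key $s_e$ and the coins $\rho_e^\sigma$ only through the $2(m+1)$ pads
$P_{s_e}(\rho_e^\sigma)$.

We replace these pads by uniform strings, one wire at a time. For each replacement, there is a circuit
that receives the $2(m+1)$ strings, simulates the rest of the experiment with $C$ hard-wired, and
reports whether $A$ is correct. Its size is $\poly(d)$, which is at most $T$ for large $d$. By
Property 3, each replacement changes the success probability by at most $1/T$. After $\nu_t$
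replacements we have reached $H_t$.
\end{proof}

\begin{claim}\label{cl:end}
We have $p_L\le1/2+2L\eta$.
\end{claim}

\begin{proof}
Let $E$ be the event that, in the last example, some wire leaving a true gate is flagged. There are at
most $2L$ wires, each with two coin strings, so $\pr[E]\le4L\eta$. The event $E$ depends only on keys
and coin strings, which are independent of the last label $y$.

Suppose that $E$ does not occur. Since gate $L$ is false, no true gate is active in the last example.
In $H_L$ the messages of the false gates are zero as well. So all messages in that example are zero,
and $y$ is not used in forming the input of $A$. The conditional success probability is then exactly
$1/2$. It follows that $p_L\le1/2+\pr[E]/2$.
\end{proof}

Since $\sum_t\nu_t\le2L$, Claims~\ref{cl:step} and~\ref{cl:end} prove Proposition~\ref{prop:no}.\qed

\section{Full Reduction: Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:space}}
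\label{sec:full}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A=A_d$. If gate $L$ is true, Proposition~\ref{prop:yes} gives $p_A(C)\ge1/2+1/L$. If it is false,
we use Proposition~\ref{prop:no} with $\eta=L^{-3}$, $L=d^{o(1)}$ and $T\ge d$. For large $d$, this
gives
\[
p_A(C)\le\frac12+\frac{2}{L^2}+\frac{2L}{T}\le\frac12+\frac1{2L}.
\]
We run $O(L^2)$ independent copies of the experiment in parallel, and accept if the fraction of
correct predictions exceeds $1/2+3/(4L)$. By Hoeffding's inequality, the error is at most $1/3$.

It remains to bound the resources, with $C$ now given as input. All pads and flags are computed
simultaneously, each in time $\polylog(d)$. The activity of a gate is an OR over at most $2L$ wires,
where each term tests whether the wire is flagged and leaves that gate. Given the activity bits, each
coordinate of $x$ is computed in time $\polylog(d)$ from data belonging to one gate. All the examples
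are therefore produced by a uniform circuit of size $\poly(d)$ and depth $\polylog(d)$. The copies of
$A$ add depth $D(d)$, and counting their successes adds depth $O(\log L)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:space}]
We first check that either assumption supplies the functions required by Fact~\ref{fact:nw}. Fix a
rational $\tau'\in(\tau,1/2)$, taking $\tau=0$ in the case of Assumption~\ref{as:six}, and let $K$ be a
large integer constant. Given $Kn$ pairs $(a_i,c_i)\in\B^n\times\B$, let $h_n$ decide whether some key
$s$ predicts at least a $(1-\tau')$-fraction of the bits $c_i$. Here the prediction is
$a_i\cdot s\bmod2$ or $F_s(a_i)$, respectively. Trying all keys computes $h_n$ in polynomial space. By
Hoeffding's inequality and a union bound over the keys, $h_n$ accepts the samples in the assumption
with probability $1-o(1)$, and accepts uniform strings with probability $o(1)$. Hence it requires
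circuits of size at least $2^{\sqrt n}$ for all large $n$.

Given an instance with $M$ gates, let $d$ be the least sufficiently large integer with $L(d)\ge M$.
By~\eqref{eq:ell}, we have $L(d)=O(M)$ and $\log d=\polylog(M)$. Pad the instance, and run the circuit
of Theorem~\ref{thm:main} with its coins supplied by the generator of Fact~\ref{fact:nw}. A majority of
the seeds give the correct answer. By Fact~\ref{fact:space}, we can take this majority, recomputing
bits as they are needed, in deterministic space
\begin{equation}\label{eq:space}
(D(d)+1)\cdot\polylog(M).
\end{equation}

If $D(d)=\polylog(d)$, then~\eqref{eq:space} and $\cc{P}$-completeness put every language of $\cc{P}$
in polylogarithmic space. Applying this to exponentially padded languages gives
$\cc{EXP}\subseteq\cc{PSPACE}$. This proves part 1.

If the conclusion of part 2 fails, then for every $c>0$ we have $D(d)\le L(d)^c$ for all large $d$. The
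bound~\eqref{eq:space} is then $M^{o(1)}$, so $\cc{P}\subseteq\cc{SPACE}(N^\epsilon)$ for every
$\epsilon>0$.
\end{proof}

\section{Weakly Learning Halfspaces in Polylogarithmic Depth}\label{sec:weak}

In this section we prove Theorem~\ref{thm:weak}. For $x\in\B^d$, write $\bar x=(x,1)\in\R^{d+1}$.
Since the cube is finite, every halfspace $f$ has a vector $w\in\R^{d+1}$ with
$f(x)\,(w\cdot\bar x)>0$ for all $x\in\B^d$. Fix a prime $p$ with $8(d+1)\le p\le16(d+1)$, and let
$N=p^3$.

\subsection{Rescaling by One Linear Dependency}

Identify $[N]$ with the set of polynomials of degree at most two over $\mathbb F_p$. Let
$g_i\in\B^{p^2}$ be the indicator vector of the graph of the $i$-th polynomial. Then
$g_i\cdot g_i=p$, and $0\le g_i\cdot g_j\le2$ for $i\ne j$.

\begin{proposition}\label{prop:spread}
For any points $x_1,\dots,x_N$, there is a nonzero $\lambda\in\R^N$ such that
\begin{equation}\label{eq:dep}
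\sum_{i=1}^N\lambda_i\,\bar x_i\,g_i^\top=0 .
\end{equation}
For any such $\lambda$, every vector $u$ in the subspace
$U=\big\{\big(|\lambda_i|\,(w\cdot\bar x_i)\big)_{i\le N}:w\in\R^{d+1}\big\}$ satisfies
$\|u\|_1^2\ge(p/2)\,\|u\|_2^2$.
\end{proposition}

\begin{proof}
The $N$ matrices $\bar x_ig_i^\top$ lie in a space of dimension $(d+1)p^2<N$, so $\lambda$ exists.
Fix $w$, and put $v_i=\lambda_i(w\cdot\bar x_i)$, so that $|v_i|=|u_i|$. Multiplying~\eqref{eq:dep} on
the left by $w^\top$ gives $\sum_jv_jg_j=0$. Taking the inner product with $g_i$, we obtain
\[
p\,|v_i|=\Big|\sum_{j\ne i}v_j\,(g_i\cdot g_j)\Big|\le2\|v\|_1 .
\]
Therefore $\|u\|_2^2\le\|u\|_\infty\|u\|_1\le(2/p)\|u\|_1^2$.
\end{proof}

\subsection{The Predictor and its Analysis}

The predictor performs least squares on the rescaled points, with the unknown label set to zero. Let
$\clip(t)=\max(-1,\min(1,t))$.

\begin{algorithm}[ht]
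\caption{Weak predictor for halfspaces}\label{alg:weak}
\begin{algorithmic}[1]
\Function{WeakPredict}{$N-1$ labeled examples, test point $x$}
\State Insert $x$ into the list of examples at a uniformly random position $I\in[N]$.
\State Let $x_1,\dots,x_N$ be the resulting points, and let $y_j$, for $j\ne I$, be the known labels.
\State Compute a nonzero solution $\lambda$ of~\eqref{eq:dep}, as a function of $(x_1,\dots,x_N)$ alone.
\State Compute the orthogonal projection $\Pi\in\R^{N\times N}$ onto $U$.
\State \Return $+1$ with probability
$\frac12+\frac12\clip\big(\sum_{j\ne I}\Pi_{Ij}\,y_j\big)$, and $-1$ otherwise.
\EndFunction
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:corr}
Suppose that $y_i=f(x_i)$ for all $i\in[N]$, where $f$ is a halfspace. Let
$t_i=\sum_{j\ne i}\Pi_{ij}y_j$. Then $\sum_{i=1}^Ny_i\,\clip(t_i)\ge p/4$.
\end{lemma}

\begin{proof}
Take $w$ with $y_i(w\cdot\bar x_i)>0$ for all $i$, and let $u\in U$ be the corresponding vector. Then
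$u\ne0$ because $\lambda\ne0$, and $y\cdot u=\|u\|_1$. With $\hat y=\Pi y$,
Proposition~\ref{prop:spread} gives
\[
y\cdot\hat y=\|\hat y\|_2^2\ \ge\ \frac{(y\cdot u)^2}{\|u\|_2^2}\ \ge\ \frac p2 .
\]
We have $|t_i-\hat y_i|=\Pi_{ii}$ and $\sum_i\Pi_{ii}=\dim U\le d+1\le p/8$. The function $\clip$ is
$1$-Lipschitz, and $|t-\clip(t)|=\max(|t|-1,0)\le t^2/4$ for all real $t$. Hence
\[
\sum_iy_i\,\clip(t_i)\ \ge\ y\cdot\hat y-\frac14\|\hat y\|_2^2-\sum_i\Pi_{ii}
\ \ge\ \frac34\cdot\frac p2-\frac p8\ =\ \frac p4 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
The training points and the test point are independent and identically distributed. So the position
$I$ is independent of the list $(x_1,\dots,x_N)$. Conditioned on this list, the success probability is
\[
\frac12+\frac1{2N}\sum_{i=1}^Ny_i\,\clip(t_i)\ \ge\ \frac12+\frac{p}{8N}\ =\ \frac12+\frac1{8p^2},
\]
by Lemma~\ref{lem:corr}. Using $O(\log d)$ fair coins, the two random choices can be simulated to
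within total variation distance $1/(16p^2)$. This leaves advantage at least
$1/(16p^2)=\Omega(1/d^2)$.

The vector $\lambda$ is a kernel vector of a $0/1$ matrix of polynomial size. If the columns of $V$
form a basis of $U$, then $\Pi=V(V^\top V)^{-1}V^\top$. So the algorithm consists of a constant number
of applications of Fact~\ref{fact:la}, together with rational arithmetic. It is uniform, has size
$\poly(d)$ and depth $\polylog(d)$, and uses $N-1=O(d^3)$ examples.
\end{proof}

\section{Conclusions and Open Problems}\label{sec:conc}

Improper learning separated halfspaces from linear programming in the study of strongly polynomial
time. Under standard assumptions, it offers no such escape from $\cc{P}$-hardness. The difficulty lies
entirely in raising the accuracy, since an inverse polynomial advantage can be obtained from linear
algebra. Several questions remain.

\begin{itemize}
\item Is depth $d^{\Omega(1)}$ necessary for constant advantage? Our reduction would give this, under
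the complexity assumption in part 2 of Corollary~\ref{cor:space}, if for every constant $K$ there were
an efficient linear pad scheme with $T\ge q^K$ and $\eta\le q^{-c}$ for some $c=c(K)>0$.

\item Our weights span many orders of magnitude, because each repair must override the error that it
repairs. Can halfspaces with inverse polynomial margin be learned in polynomial size and
polylogarithmic depth~\cite{LS13}?

\item Proposition~\ref{prop:no} applies only to predictors smaller than the security bound $T$. Can
general halfspaces be learned in polylogarithmic depth if an arbitrary quasi-polynomial size is allowed?

\item Can Theorem~\ref{thm:main} be proved from one-way functions alone, or with no cryptographic
assumption?
\end{itemize}

\begin{thebibliography}{BGJPVW16}
\small

\bibitem[AW17]{AW17} J.~Alman and R.~Williams. Probabilistic rank and matrix rigidity. \emph{STOC}, 2017.

\bibitem[BBTV25]{BBTV25} K.~Bangachev, G.~Bresler, S.~Tiegel, and V.~Vaikuntanathan. Near-optimal
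time-sparsity trade-offs for solving noisy linear equations. \emph{STOC}, 2025. arXiv:2411.12512.

\bibitem[Ber84]{Ber84} S.~Berkowitz. On computing the determinant in small parallel time using a small
number of processors. \emph{Inform. Process. Lett.}, 18, 1984.

\bibitem[BFNW93]{BFNW93} L.~Babai, L.~Fortnow, N.~Nisan, and A.~Wigderson. BPP has subexponential time
simulations unless EXPTIME has publishable proofs. \emph{Comput. Complexity}, 3, 1993.

\bibitem[BGH82]{BGH82} A.~Borodin, J.~von zur Gathen, and J.~Hopcroft. Fast parallel matrix and GCD
computations. \emph{Inform. and Control}, 52, 1982.

\bibitem[BGJPVW16]{BGJPVW16} N.~Bitansky, S.~Goldwasser, A.~Jain, O.~Paneth, V.~Vaikuntanathan, and
B.~Waters. Time-lock puzzles from randomized encodings. \emph{ITCS}, 2016.

\bibitem[BIPSW18]{BIPSW18} D.~Boneh, Y.~Ishai, A.~Passel\`egue, A.~Sahai, and D.~Wu. Exploring crypto
dark matter: New simple PRF candidates and their applications. \emph{TCC}, 2018.

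\bibitem[BKW03]{BKW03} A.~Blum, A.~Kalai, and H.~Wasserman. Noise-tolerant learning, the parity problem,
and the statistical query model. \emph{J. ACM}, 50, 2003.

\bibitem[Bor77]{Bor77} A.~Borodin. On relating time and space to size and depth.
\emph{SIAM J. Comput.}, 6, 1977.

\bibitem[CHL24]{CHL24} A.~da Cunha, M.~M. H{\o}gsgaard, and K.~G. Larsen. Optimal parallelization of
boosting. \emph{NeurIPS}, 2024. arXiv:2408.16653.

\bibitem[Dan16]{Dan16} A.~Daniely. Complexity theoretic limitations on learning halfspaces.
\emph{STOC}, 2016.

\bibitem[DeV07]{DeV07} R.~DeVore. Deterministic constructions of compressed sensing matrices.
\emph{J. Complexity}, 23, 2007.

\bibitem[DF19]{DF19} A.~Daniely and V.~Feldman. Locally private learning without interaction requires
separation. \emph{NeurIPS}, 2019. arXiv:1809.09165.

\bibitem[DKMR22]{DKMR22} I.~Diakonikolas, D.~M. Kane, P.~Manurangsi, and L.~Ren. Cryptographic hardness
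of learning halfspaces with Massart noise. \emph{NeurIPS}, 2022.

\bibitem[DLR79]{DLR79} D.~Dobkin, R.~Lipton, and S.~Reiss. Linear programming is log-space hard for P.
\emph{Inform. Process. Lett.}, 8, 1979.

\bibitem[DR24]{DR24} D.~Dadush and A.~Ramachandran. Strongly polynomial frame scaling to high precision.
\emph{SODA}, 2024.

\bibitem[DTK23]{DTK23} I.~Diakonikolas, C.~Tzamos, and D.~M. Kane. A strongly polynomial algorithm for
approximate Forster transforms and its application to halfspace learning. \emph{STOC}, 2023.

\bibitem[Fis01]{Fis01} M.~Fischlin. Cryptographic limitations on parallelizing membership and equivalence
queries with applications to random-self-reductions. \emph{Theoret. Comput. Sci.}, 268, 2001.

\bibitem[For02]{For02} J.~Forster. A linear lower bound on the unbounded error probabilistic
communication complexity. \emph{J. Comput. System Sci.}, 65, 2002.

\bibitem[Gol77]{Gol77} L.~Goldschlager. The monotone and planar circuit value problems are log space
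complete for P. \emph{SIGACT News}, 9, 1977.

\bibitem[HLW94]{HLW94} D.~Haussler, N.~Littlestone, and M.~Warmuth. Predicting $\{0,1\}$-functions on
randomly drawn points. \emph{Inform. and Comput.}, 115, 1994.

\bibitem[KL24]{KL24} A.~Karbasi and K.~G. Larsen. The impossibility of parallelizing boosting.
\emph{ALT}, 2024. arXiv:2301.09627.

\bibitem[KvM02]{KvM02} A.~Klivans and D.~van Melkebeek. Graph nonisomorphism has subexponential size
proofs unless the polynomial-time hierarchy collapses. \emph{SIAM J. Comput.}, 31, 2002.

\bibitem[LS13]{LS13} P.~Long and R.~Servedio. Algorithms and hardness results for parallel large margin
learning. \emph{J. Mach. Learn. Res.}, 14, 2013.

\bibitem[LTF26]{LTF26} Y.~Li, J.~Tang, and C.~Fang. Strongly polynomial linear programming in
$O(nm^2+m^{50})$ operations. arXiv:2612.15390, 2026.

\bibitem[LWY24]{LWY24} X.~Lyu, H.~Wu, and J.~Yang. The cost of parallelizing boosting. \emph{SODA}, 2024.
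arXiv:2402.15145.

\bibitem[Mul87]{Mul87} K.~Mulmuley. A fast parallel algorithm to compute the rank of a matrix over an
arbitrary field. \emph{Combinatorica}, 7, 1987.

\bibitem[NW94]{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness.
\emph{J. Comput. System Sci.}, 49, 1994.

\bibitem[Sar92]{Sar92} K.~Sarkaria. Tverberg's theorem via number fields. \emph{Israel J. Math.}, 79, 1992.

\bibitem[Sch90]{Sch90} R.~Schapire. The strength of weak learnability. \emph{Machine Learning}, 5, 1990.

\bibitem[Tie23]{Tie23} S.~Tiegel. Hardness of agnostically learning halfspaces from worst-case lattice
problems. \emph{COLT}, 2023.

\bibitem[Val84]{Val84} L.~Valiant. A theory of the learnable. \emph{Comm. ACM}, 27, 1984.

\bibitem[VL92]{VL92} J.~S. Vitter and J.-H. Lin. Learning in parallel. \emph{Inform. and Comput.}, 96, 1992.

\bibitem[VNSRK03]{VNSRK03} V.~Vinod, A.~Narayanan, K.~Srinathan, C.~Pandu Rangan, and K.~Kim. On the
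power of computational secret sharing. \emph{INDOCRYPT}, 2003.

\end{thebibliography}

\end{document}
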